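# Nonlinear regression with two-way fixed effects and its inference on sparse networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonlinear regression with one fixed effect for each of the two units behind an observation is a standard tool for matched, dyadic and panel data. For general link functions, previous inference methods require that most pairs are observed, or that the data contain small blocks of observations sharing their fixed effects. This paper proposes a polynomial-time estimator for any increasing analytic link, including the probit, that needs neither. With $N$ observations and covariates that have idiosyncratic variation, the estimator is $\sqrt N$-consistent and asymptotically normal on every network whose average degree grows faster than $\log^{14}N$. No connectivity is assumed. On networks with a spectral gap, a minimum degree growing faster than $\log^6N$ suffices, and the estimator attains the Cramér–Rao bound. The method removes the incidental parameter bias to a growing order by solving the estimating equations over triangular matrices.

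*Keywords:* Fixed effects; Incidental parameters; Matched data; Bias correction; Sparse networks

## 1. Introduction

Many data sets record outcomes of pairs, such as a worker and a firm, a student and a test item, or a patient and a physician. Such data form a network whose nodes are the units and whose edges are the observations. Since Abowd et al. (1999), it has been common to control for unobserved heterogeneity by giving every node a parameter. For a binary or count outcome $Y_e$ on the edge $e=\{i,j\}$, the model is

$$
\mathbb E Y_e=F(\eta_e),\qquad \eta_e=x_e^T\beta+\alpha_i+\alpha_j, \tag{1}
$$

where $F$ is a known link, $x_e$ is a covariate vector and the $\alpha_i$ are unknown fixed effects. The goal is inference on $\beta$. In most matched data sets, only a small fraction of the possible pairs is observed.

The obstacle is the incidental parameter problem (Neyman and Scott, 1948). Suppose there are $n$ nodes and $N$ edges, so that the average degree is $d=2N/n$. The usual heuristic (Fernández-Val and Weidner, 2018) gives the maximum likelihood estimator a bias of order $1/d$, against a standard deviation of order $N^{-1/2}$. By the same count, a first-order correction needs $d\gg n^{1/3}$, and a correction of any fixed order needs $d$ to be a power of $n$.

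Previous work follows three main lines. The first corrects the leading bias for general links, when essentially all pairs are observed (Fernández-Val and Weidner, 2016; Dzemski, 2019). The second uses a special link. Jochmans and Weidner (2019) study the linear model on general networks, while Charbonneau (2017) and Graham (2017) eliminate the effects from the logit model using configurations of four nodes. Exact elimination is exceptional: in a binary panel with two periods, the information for $\beta$ vanishes unless the link is logistic (Chamberlain, 2010).

The third line, which is the closest to this paper, removes higher-order bias. It includes the split-panel jackknife (Dhaene and Jochmans, 2015), exact and approximate functional differencing (Bonhomme, 2012; Dhaene and Weidner, 2023; Bonhomme and Dano, 2024), and the moment conditions of Bonhomme et al. (2024), which are orthogonal to the nuisance parameters to any fixed order. These constructions work with blocks of observations that share fixed effects. A sparse network need not contain any useful small block. If the edges of a block form a forest, the terms $\alpha_i+\alpha_j$ can reproduce any vector of indices on it, so the block alone says nothing about $\beta$. In a network without short cycles, every small block is a forest.

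In this paper, we construct an estimator that is valid at polylogarithmic degree for every increasing analytic link, whether or not the network has short cycles. It converts the outcomes into pseudo-outcomes that follow a *linear* fixed effects model, up to an error that is negligible in every fixed direction. Weighted least squares then gives the inference. To our knowledge, this is the first $\sqrt N$ inference result for model (1) with a general link on arbitrary sparse networks. Table 1 gives a comparison.

**Table 1.** Scope of inference methods for model (1).

| Method | general link | polylogarithmic degree | no short cycles needed |
|---|:-:|:-:|:-:|
| First-order bias correction | ✓ | ✗ | ✗ |
| Linear least squares | ✗ | ✓ | ✓ |
| Four-node conditional logit | ✗ | ✓ | ✗ |
| Fixed-order orthogonal moments on blocks | ✓ | ✗ | ✗ |
| Current method | ✓ | ✓ | ✓ |

Several ingredients are known. Estimating the terms of a Taylor expansion by products of independent estimates underlies higher-order influence functions (Robins et al., 2008) and the estimators of Koltchinskii and Li (2023). Kong and Valiant (2017) use triangular matrices to sum over increasing sequences of indices. We also use recursive spectral partitioning (Kannan et al., 2004) and a maximum-norm bound for Laplacian systems of the type proved by Kelner and Maymounkov (2011). The difficulty specific to our problem is that different subsamples contain different edges, so their means are different nonlinear functions of the unknown effects. The new step is a triangular system that inverts all of these functions together.

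Section 2 introduces the model and the algorithm. Section 3 gives the inference theory under a generic connectivity condition. Section 4 shows that this condition can be arranged on any network of large enough average degree. Section 5 concludes, and all proofs are in the appendix.

## 2. Network regression model with fixed effects

We write $\|\cdot\|$ or $\|\cdot\|_2$ for the Euclidean norm of a vector and the spectral norm of a matrix, and $\|\cdot\|_\infty$ for the maximum norm and its induced matrix norm. The coordinatewise product is $\circ$, the all-one vector is $\mathbf 1$, and $v_S$ is the restriction of $v$ to $S$. We put $\ell=\log N$. Limits are taken as $N\to\infty$, and inequalities are asserted for large $N$. The positive constants $c,C$ do not depend on $N$ or on the network.

### 2.1. A single-index model on the edges

The network $G$ is a fixed graph with $n$ nodes and $N$ edges. Parallel edges are allowed, while loops and isolated nodes are not. The outcomes are independent and satisfy (1), with $\beta\in\mathbb R^p$ and $p$ fixed. Except in Theorem 3, the covariates are also fixed. A bipartite $G$ gives matched data, unbalanced panels with individual and time effects, and directed data with sender and receiver effects.

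The algorithm uses a well-connected version of $G$.

**Definition 1.** A *refinement* $H$ of $G$ is obtained by deleting edges and splitting nodes into copies, with each remaining edge attached to one copy of each endpoint. Isolated copies are dropped. Let $E^\circ$ be the edge set of $H$, let $d_i$ be its degrees, and define its incidence matrix by $(Bu)_e=u_i+u_j$. We call $H$ a *$(\gamma,D)$-refinement*, where $0<\gamma\le1$, if all $d_i\ge D$ and

$$
\|Bu\|^2\ \ge\ \gamma\min_{u'\in\ker B}\sum_i d_i(u_i-u_i')^2\qquad\text{for all }u. \tag{2}
$$

Condition (2) says that the nonzero eigenvalues of the normalized signless Laplacian are at least $\gamma$. For bipartite $H$, it says that every component has spectral gap at least $\gamma$.

From now on, vectors are indexed by $E^\circ$, we write $m=|E^\circ|$, and $X$ is the $m\times p$ covariate matrix. Define

$$
\mathcal V=\operatorname{col}(X)+\operatorname{col}(B).
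$$

Giving each copy of node $i$ the value $\alpha_i$ shows that $\eta\in\mathcal V$.

### 2.2. Estimation method

We first describe the idea at the population level. Split the edges into folds $E_0,\dots,E_K$, and let

$$
\Pi_sf=\arg\min_{z\in\mathcal V}\sum_{e\in E_s}(f_e-z_e)^2
$$

be the least squares reconstruction from fold $s$. Suppose fold $E_0$ has produced a pilot estimate $\hat\eta\in\mathcal V$, with error $v=\eta-\hat\eta$. Put

$$
r_e=\frac{Y_e-F(\hat\eta_e)}{F'(\hat\eta_e)},\qquad
g_e(z)=\sum_{k\ge2}c_{k,e}z^k,\qquad
c_{k,e}=\frac{F^{(k)}(\hat\eta_e)}{k!\,F'(\hat\eta_e)}. \tag{3}
$$

Outside $E_0$, the conditional mean of $r_e$ is $v_e+g_e(v_e)$. Thus $\hat\eta+r$ estimates $\eta$ with bias $g(v)=(g_e(v_e))_e$. The vectors $y_s=\Pi_sr$, $1\le s\le K$, are conditionally independent. Since $\Pi_sv=v$, their conditional means are

$$
\bar y_s=v+\Pi_s\,g(v). \tag{4}
$$

Solving (4) with $y_s$ in place of $\bar y_s$ would create new bias, because $g$ multiplies the noise by itself. We therefore replace each number $v_e$ by a strictly upper triangular matrix $U_e$, and enter $y_s$ at position $(s,s+1)$. Products of such matrices run through increasing indices, so no fold is used twice in one product. We will show that, at the population level, $\mathbf 1$ is almost an eigenvector of $U_e$ with eigenvalue $v_e$. The first row sum of $g_e(U_e)$ then estimates $g_e(v_e)$.

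For a family of matrices $U=(U_e)$, write $U(a,b)\in\mathbb R^{E^\circ}$ for the vector of their $(a,b)$ entries, and $g(U)$ for the family $(g_e(U_e))$. Let $M$ be a known bound on $|\eta_e|$, and put $J=[-M-1,M+1]$.

**Algorithm 1 (Triangular bias correction).** Given a refinement $H$ and a positive continuous weight function $\omega$ on $J$:

1. Set $K=\lceil\log_2N\rceil$. Assign the edges of $H$ independently and uniformly to $E_0,\dots,E_K$. Put $E'=E^\circ\setminus E_0$.

2. Let $\bar F$ equal $F$ on $J$, continued along its tangent lines outside $J$. Find $\hat\eta\in\mathcal V$ with
$$\sum_{e\in E_0}\{\bar F(\hat\eta_e)-Y_e\}z_e=0\qquad\text{for all }z\in\mathcal V.$$

3. Compute $r$ from (3), and $y_s=\Pi_sr$ for $1\le s\le K$.

4. Find strictly upper triangular $(K+1)\times(K+1)$ matrices $U_e$ with
$$
U(a,b)+\Pi_a\,g(U)(a,b)=\mathbb 1\{b=a+1\}\,y_a,\qquad 1\le a<b\le K+1. \tag{5}
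$$

5. For a fixed function $h$ that is analytic near $J$, let
$$\psi_e(z)=h(\hat\eta_e+z)-h(\hat\eta_e)-h'(\hat\eta_e)\{z+g_e(z)\}.$$
Define the pseudo-outcomes
$$
\tilde h_e=h(\hat\eta_e)+h'(\hat\eta_e)r_e+\{\psi_e(U_e)\mathbf 1\}_1,\qquad e\in E'. \tag{6}
$$
Write $\tilde\eta$ for the case $h(t)=t$, in which $\psi_e=-g_e$.

6. Let $\hat\beta$ be the coefficient of $x_e$ in the least squares regression, over $E'$ and with weights $\omega(\hat\eta_e)$, of $\tilde\eta_e$ on $x_e$ and the node indicators of the original graph $G$.

If a step is not well defined, set $\hat\beta=0$.

System (5) is an explicit recursion in $b-a$, because

$$
g(U)(a,b)=\sum_{k\ge2}\ \sum_{a=a_0<\dots<a_k=b}c_k\circ U(a_0,a_1)\circ\dots\circ U(a_{k-1},a_k) \tag{7}
$$

involves only shorter intervals. It takes $O(K^2)$ linear regressions and $O(K^4N)$ further operations. For example, the estimate of $g(v)$ begins with

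$$
c_2\circ y_1\circ y_2+c_3\circ y_1\circ y_2\circ y_3
-c_2\circ y_1\circ\Pi_2(c_2\circ y_2\circ y_3)
-c_2\circ\Pi_1(c_2\circ y_1\circ y_2)\circ y_3+\cdots.
$$

## 3. Generic inference theory

We make the following assumptions.

**Assumption 1 (Bounded scale and analytic link).** For a constant $M$ and all edges $e$,
$$\|x_e\|\le M,\quad |\eta_e|\le M,\quad \operatorname{Var}(Y_e)\ge 1/M,\quad \mathbb E\exp\{|Y_e-F(\eta_e)|/M\}\le2.$$
The link $F$ is real analytic in a neighborhood of $J$, and $F'>0$ on $J$.

This covers probit, logit, complementary log-log and Poisson regression. Only the mean of $Y_e$ has to be correctly specified.

**Assumption 2 (Connectivity).** $H$ is a $(\gamma,D)$-refinement with $m\ge N/2$, and
$$\varepsilon_N:=\frac{\ell^3}{\gamma^2\sqrt D}\to0.$$

**Assumption 3 (Non-collinearity).** For a constant $\kappa>0$ and all $b,u$, we have $\|Xb+Bu\|^2\ge\kappa m\|b\|^2$.

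Section 4 verifies the last two assumptions. Let $\mathcal G$ be the $\sigma$-field generated by the folds and the outcomes in $E_0$, and put

$$\tau=\sqrt{\varepsilon_N}\,\gamma/\ell.$$

The first result controls the pilot on every edge, including the edges it has not seen.

**Proposition 1 (Uniform consistency of the pilot).** *Under Assumptions 1–3, there is an event $\mathcal A\in\mathcal G$ with $\mathbb P(\mathcal A)\to1$ on which Steps 1–5 are well defined and $\|\hat\eta-\eta\|_\infty\le\tau$.*

This accuracy may be only a negative power of $\log N$. The next theorem shows that the pseudo-outcomes nevertheless have bias at most $1/N$.

**Theorem 1 (Linearization).** *Let Assumptions 1–3 hold, and put $\xi_e=\{Y_e-F(\eta_e)\}/F'(\hat\eta_e)$. On $\mathcal A$,*

$$\tilde h_e=h(\eta_e)+h'(\hat\eta_e)\xi_e+\rho_e,\qquad e\in E',$$

*where*

$$\|\mathbb E(\rho\mid\mathcal G)\|_\infty\le N^{-1},\qquad \|\operatorname{Cov}(\rho\mid\mathcal G)\|\le C\varepsilon_N.$$

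*In particular, every $\mathcal G$-measurable vector $w$ satisfies, on $\mathcal A$,*

$$
\mathbb E\{(w^T\rho)^2\mid\mathcal G\}\le(C\varepsilon_N+N^{-1})\|w\|^2. \tag{8}
$$

We now turn to $\beta$. Let $\Omega=\operatorname{diag}\{\omega(\hat\eta_e):e\in E'\}$. Let $\tilde X$ be the residual from the $\Omega$-weighted regression of $X_{E'}$ on the node indicators of $G$, and put $\hat{\mathcal I}=\tilde X^T\Omega\tilde X$. Its population version $\mathcal I$ is defined by

$$
b^T\mathcal Ib=\min_{a\in\mathbb R^n}\sum_{e=\{i,j\}\in E^\circ}\omega(\eta_e)(x_e^Tb+a_i+a_j)^2. \tag{9}
$$

**Theorem 2 (Asymptotic distribution of $\hat\beta$).** *Under Assumptions 1–3, the following statements hold.*

*(i) $\|\hat\beta-\beta\|=O_P(N^{-1/2})$. For any unit vector $t$, with $w=\Omega\tilde X\hat{\mathcal I}^{-1}t$,*

$$\frac{t^T(\hat\beta-\beta)}{(\sum_{e\in E'}w_e^2r_e^2)^{1/2}}\xrightarrow{d}\mathcal N(0,1).$$

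*(ii) If $\operatorname{Var}(Y_e)=\sigma^2(\eta_e)$ for a positive continuous function $\sigma^2$ on $J$, and $\omega=(F')^2/\sigma^2$, then*

$$\mathcal I^{1/2}(\hat\beta-\beta)\xrightarrow{d}\mathcal N(0,I_p).$$

For Bernoulli or Poisson outcomes, the matrix $\mathcal I$ in part (ii) is the Fisher information for $\beta$ in the observations $E^\circ$, with $\alpha$ unknown. Hence $\hat\beta$ attains the Cramér–Rao bound for those observations. Neither the sample splitting nor the node splitting costs any first-order efficiency.

**Remark 1.** Theorem 1 also covers average partial effects. With $h=F'$ and equal weights, it gives a $\sqrt N$-consistent estimate of the average of $F'(\eta_e)$ over $E'$. Multiplying by $\hat\beta_k$ estimates the average partial effect of the $k$th covariate at the same rate.

## 4. The connectivity condition on sparse networks

We consider first the case where nothing is assumed about the shape of $G$, and then the case where $G$ has a spectral gap.

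### 4.1. The general situation: arbitrary networks

A network may have bottlenecks, many components and many nodes of small degree. All of these can be handled by discarding a small fraction of the edges.

**Proposition 2 (Existence of a refinement).** *Let $0<\theta<1/6$ and $L=\lceil\log_2(1/\theta)\rceil$. Every $G$ has a $(\gamma,D)$-refinement, computable in polynomial time, with*

$$m\ge(1-3\theta)N,\qquad\gamma=\frac{\theta^2}{8\log_2^2(2N)},\qquad D=\frac{\theta d}{2L}.$$

This gives our main result.

**Theorem 3 (Inference on arbitrary networks).** *Let $G$ be any sequence of networks with $d/\log^{14}N\to\infty$. Suppose the $x_e$ are independent with $\operatorname{Cov}(x_e)\succeq\kappa_0I_p$ for a constant $\kappa_0>0$. Suppose also that the model and Assumption 1 hold conditionally on the covariates. Use the refinement of Proposition 2 with $\theta=(\ell^{14}/d)^{1/11}$. Then $m/N\to1$, and the conclusions of Theorem 2 hold.*

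The distribution of $x_e$ may depend on $G$ and $\alpha$ in any way. The covariates can therefore be strongly related to the fixed effects, which is the usual reason for including those effects.

### 4.2. The well-connected situation: networks with a spectral gap

If $G$ itself satisfies (2), we can take $H=G$. Assumption 3 is then the ordinary requirement that the covariates are not collinear with the node indicators, and Theorem 2 immediately gives the following.

**Corollary 1 (Full efficiency).** *Suppose $G$ satisfies (2) with a constant $\gamma$, and its minimum degree satisfies $D/\log^6N\to\infty$. Under Assumptions 1 and 3 with $H=G$, Theorem 2 holds with the sum in (9) taken over all observations.*

The spectral condition holds for complete panels. It also holds with probability tending to one when the pairs of a complete or complete bipartite graph are observed independently with a common probability, and all expected degrees grow faster than $\log n$ (Chung and Radcliffe, 2011).

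## 5. Conclusion

For analytic links, the incidental parameter problem does not prevent $\sqrt N$ inference with two-way fixed effects once the average degree exceeds a fixed power of $\log N$. The network needs neither short cycles nor global connectivity.

The result is asymptotic. The exponents 14 and 6 have not been optimized, and we have not studied finite-sample performance. On arbitrary networks, efficiency is relative to the retained edges, since a few bottleneck edges can affect the Fisher information. The indices are assumed bounded, so sparsity here means that few pairs are observed, and not that positive outcomes are rare. Finding the smallest sufficient degree, and allowing lagged outcomes, are natural next steps.

## Appendix A. Basic properties of the folds

Assumptions 1–3 are in force in Appendices A–C. We first show that every fold sees all of $\mathcal V$.

**Lemma 1 (Norm preservation).** *Every $z\in\mathcal V$ satisfies*

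$$
\|z\|_\infty^2\le\frac{C}{\gamma D}\|z\|^2. \tag{10}
$$

*With probability tending to one, for all $0\le s\le K$ and $z\in\mathcal V$,*

$$
\tfrac12\|z\|^2\le(K+1)\|z_{E_s}\|^2\le\tfrac32\|z\|^2. \tag{11}
$$

*Proof.* Write $z=Xb+Bu$. Assumption 3 gives $\|b\|\le C\|z\|/\sqrt m$. Hence $\|Xb\|_\infty\le C\|z\|/\sqrt m$ and $\|Bu\|\le C\|z\|$. After subtracting an element of $\ker B$ from $u$, condition (2) gives, for each edge $e=\{i,j\}$ of $H$,

$$\|Bu\|^2\ge\gamma D(u_i^2+u_j^2)\ge\gamma D(Bu)_e^2/2.$$

Since $\gamma D\le m$, this proves (10).

We use the following case of the matrix Chernoff inequality (Tropp, 2012, Theorem 1.1). If independent positive semidefinite $q\times q$ matrices have norms at most $R$ and their sum has mean $I_q$, then the sum has all eigenvalues in $[1/2,3/2]$ with probability at least $1-2q\exp\{-1/(10R)\}$.

Let $\zeta_e^T$ be the rows of a matrix whose columns are an orthonormal basis of $\mathcal V$. By (10), $\|\zeta_e\|^2\le C/(\gamma D)$. Apply the inequality to the matrices $(K+1)\mathbb 1\{e\in E_s\}\zeta_e\zeta_e^T$. The probability that (11) fails is at most $2N(K+1)\exp(-c\gamma D/K)$. This tends to zero because $\gamma D\ge\ell^6/\varepsilon_N^2$. ∎

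From now on, we condition on folds satisfying (11). Let $d_{i,s}$ be the degree of node $i$ of $H$ in fold $s$. The columns of $B$ and the vector $\mathbf 1$ belong to $\mathcal V$, so

$$
\tfrac12d_i\le(K+1)d_{i,s}\le\tfrac32d_i,\qquad (K+1)|E_s|\le\tfrac32m. \tag{12}
$$

Let $P_s$ be the orthogonal projection of $\mathbb R^{E_s}$ onto $\{z_{E_s}:z\in\mathcal V\}$, and define

$$
[f]_s=\max_i\frac1{d_{i,s}}\Big|\sum_{e\in E_s,\,e\ni i}f_e\Big|+\sqrt{K/m}\,\|P_sf_{E_s}\|.
$$

**Lemma 2 (Stability in the maximum norm).** *Let the weights $a_e$ lie between two positive constants. If $z\in\mathcal V$ satisfies*

$$
\sum_{e\in E_s}(a_ez_e-f_e)z'_e=0\qquad\text{for all }z'\in\mathcal V, \tag{13}
$$

*then $\|z\|_\infty\le C(\ell/\gamma)[f]_s$.*

The lemma is deterministic, so the weights may depend on $f$.

*Proof.* Write $z=Xb+Bu$. Taking $z'=z$ gives $\|z_{E_s}\|\le C\|P_sf_{E_s}\|$. By (11) and Assumption 3, $\|b\|\le C[f]_s$.

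Let $W$ and $\Delta$ be the adjacency and degree matrices of fold $s$ with edge weights $a_e$, and put $Q=I+\Delta^{-1}W$. Taking the columns of $B$ as $z'$ in (13) gives $Qu=\phi$, where

$$\phi_i=\Delta_{ii}^{-1}\sum_{e\in E_s,\,e\ni i}(f_e-a_ex_e^Tb),\qquad\|\phi\|_\infty\le C[f]_s.$$

The matrix $Q$ is self-adjoint for the inner product weighted by $\Delta$. Its spectrum lies in $[0,2]$, and its quadratic form is $\sum_{e\in E_s}a_e(Bu)_e^2$. By (11), its kernel is $\ker B$. By (2), (11) and (12), its nonzero eigenvalues are at least $c\gamma$.

We may take $u$ to be $\Delta$-orthogonal to $\ker B$. Put $T=I-Q/2=(I-\Delta^{-1}W)/2$. Then $u=\frac12\sum_{k\ge0}T^k\phi$. Since $\Delta^{-1}W$ is stochastic, $\|T\|_\infty\le1$. The spectral bound also gives

$$\|T^k\phi\|_\infty\le\Big(\frac{\operatorname{tr}\Delta}{\min_i\Delta_{ii}}\Big)^{1/2}\exp(-c\gamma k)\|\phi\|_\infty\le C\sqrt N\exp(-c\gamma k)\|\phi\|_\infty.$$

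Use the first bound for $k\le C\ell/\gamma$ and the second for larger $k$. This gives $\|u\|_\infty\le C(\ell/\gamma)\|\phi\|_\infty$, and the lemma follows. ∎

We record two consequences. First, (12) gives $[f]_s\le C\|f\|_\infty$. Lemma 2 with unit weights and (11) therefore show that, for some $\Lambda=C\ell/\gamma\ge1$,

$$
\|\Pi_s\|_\infty\le\Lambda,\qquad\|\Pi_s\|_2\le\sqrt{2(K+1)}\le\Lambda,\qquad\Lambda\tau=C\sqrt{\varepsilon_N}\to0. \tag{14}
$$

Second, suppose $f$ has independent, centered and uniformly sub-exponential coordinates on $E_s$. Bernstein's inequality, (12) and a union bound over at most $2N$ nodes bound the second moment of the first term of $[f]_s$ by $C\{K\ell/D+(K\ell/D)^2\}$. Also,

$$\mathbb E\|P_sf_{E_s}\|^2\le C\dim\mathcal V\le C(p+2m/D).$$

Thus $\mathbb E[f]_s^2\le C\ell^2/D$, and any solution of (13) satisfies

$$
\mathbb E\|z\|_\infty^2\le\frac{C\ell^4}{\gamma^2D}=C\varepsilon_N\tau^2. \tag{15}
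$$

*Proof of Proposition 1.* By (11), each $\Pi_s$ is well defined. The equations in Step 2 are the first-order conditions for minimizing

$$\sum_{e\in E_0}\Big\{\int_0^{z_e}\bar F(t)\,dt-Y_ez_e\Big\}$$

over $z\in\mathcal V$. This function is strongly convex by (11), so $\hat\eta$ exists and is unique. The vector $z=\hat\eta-\eta$ satisfies (13) with $s=0$ and $f_e=Y_e-F(\eta_e)$, where $a_e$ is a secant slope of $\bar F$. By (15) and Markov's inequality, $\|z\|_\infty\le\tau$ with probability at least $1-C\varepsilon_N$. In that case every $\hat\eta_e$ lies in $J$. Let $\mathcal A$ be the intersection of this event with (11). ∎

## Appendix B. Bias and variance of the correction

We work on $\mathcal A$, and all expectations are conditional on $\mathcal G$. The series $g_e$ and $\psi_e$ have no constant or linear term. By analyticity and the compactness of $J$, there is a constant $A\ge1$ such that their $k$th coefficients are bounded by $A^{k-1}$, and they represent the corresponding functions for $|z|<1/A$.

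For $k\ge2$, write $R_k(y_1,\dots,y_k)=\psi(U)(1,k+1)$. The last term in (6) is the $e$th coordinate of

$$R=\sum_{k=2}^KR_k(y_1,\dots,y_k).$$

**Lemma 3 (Multilinear bounds).** *Let $U$ solve (5) for arbitrary vectors $y_1,\dots,y_K$. Then $U(a,a+k)$ is multilinear in $y_a,\dots,y_{a+k-1}$, and $R_k$ is multilinear in $y_1,\dots,y_k$. Moreover,*

$$
\|U(a,a+k)\|_\infty\le2(8A\Lambda)^{k-1}\prod_{j=a}^{a+k-1}\|y_j\|_\infty, \tag{16}
$$

*and, for each $1\le s\le k$,*

$$
\|R_k(y_1,\dots,y_k)\|_2\le16A(8A\Lambda)^{k-2}\|y_s\|_2\prod_{j\le k,\ j\ne s}\|y_j\|_\infty. \tag{17}
$$

*Proof.* Multilinearity follows from (5) and (7) by induction, since the factors in (7) use disjoint sets of folds. Define $t_1=1$ and

$$t_k=\Lambda\sum_{j\ge2}A^{j-1}\sum_{k_1+\dots+k_j=k}t_{k_1}\cdots t_{k_j},\qquad k\ge2,$$

where all $k_i\ge1$. For $\nu\in\{2,\infty\}$, we have $\|f\circ f'\|_\nu\le\|f\|_\nu\|f'\|_\infty$ and $\|\Pi_a\|_\nu\le\Lambda$. Use the $\nu$-norm for the factor containing $y_s$ and the maximum norm for the other factors. Induction gives

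$$\|U(a,a+k)\|_\nu\le t_k\|y_s\|_\nu\prod_{a\le j<a+k,\ j\ne s}\|y_j\|_\infty,\qquad a\le s<a+k.$$

Formula (7), with $\psi$ in place of $g$, gives the same bound for $R_k$ with $t_k/\Lambda$ in place of $t_k$.

It remains to bound $t_k$. Put $z_0=1/(8A\Lambda)$ and $S_k=\sum_{i\le k}t_iz_0^i$, so that $S_1=z_0$. If $S_k\le2z_0$, then

$$S_{k+1}\le z_0+\frac{\Lambda AS_k^2}{1-AS_k}\le z_0+\tfrac23z_0.$$

Hence $S_k\le2z_0$ for all $k$, and $t_k\le2(8A\Lambda)^{k-1}$. ∎

By (4) and (14),

$$
\|\bar y_s\|_\infty\le\tau+2A\Lambda\tau^2\le2\tau. \tag{18}
$$

**Lemma 4 (Bias).** $\|\mathbb ER-\psi(v)\|_\infty\le N^{-1}$.

*Proof.* Let $\bar U$ solve (5) with $\bar y_s$ in place of $y_s$. By multilinearity and the independence of $y_1,\dots,y_K$,

$$\mathbb ER_e=\{\psi_e(\bar U_e)\mathbf 1\}_1,$$

where $R_e$ denotes the $e$th coordinate of $R$. Give $\mathbb R^{K+1}$ the norm $|x|_*=\max_a2^{-a}|x_a|$, and use the same symbol for the induced matrix norm. By (16) and (18),

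$$|\bar U_e|_*=\max_a\sum_{b>a}2^{b-a}|\bar U_e(a,b)|\le8\tau\sum_{k\ge1}(32A\Lambda\tau)^{k-1}\le16\tau.$$

Define the eigenvector defects $\delta_e=\bar U_e\mathbf 1-v_e\mathbf 1$, and put $\delta_*=\max_e|\delta_e|_*$. We have the identity

$$(\bar U_e^k-v_e^kI)\mathbf 1=\sum_{j=0}^{k-1}v_e^{k-1-j}\bar U_e^{\,j}\delta_e.$$

It gives, for both $\chi=g$ and $\chi=\psi$,

$$
|\chi_e(\bar U_e)\mathbf 1-\chi_e(v_e)\mathbf 1|_*\le\sum_{k\ge2}k(16A\tau)^{k-1}\delta_*\le C\tau\delta_*. \tag{19}
$$

Now fix $a\le K$, sum (5) over $b$, and subtract (4) with $s=a$. Writing $\delta(a)$ for the vector of $a$th coordinates of the $\delta_e$, we obtain

$$\delta(a)=-\Pi_a\Big(\{g_e(\bar U_e)\mathbf 1\}_a-g_e(v_e)\Big)_{e\in E^\circ}.$$

By (14) and (19),

$$2^{-a}\|\delta(a)\|_\infty\le C\Lambda\tau\delta_*\le\delta_*/2,\qquad a\le K.$$

The last row of $\bar U_e$ is zero, so $\delta(K+1)=-v$. It follows that $\delta_*\le2^{-K-1}\tau$. Finally, the first coordinate in (19) with $\chi=\psi$ gives

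$$|\mathbb ER_e-\psi_e(v_e)|\le C\tau^22^{-K}\le N^{-1}.\qquad∎$$

**Lemma 5 (Variance).** $\|\operatorname{Cov}(R)\|\le C\varepsilon_N$.

*Proof.* We have $y_s-\bar y_s=\Pi_s\xi$, and the $\xi_e$, $e\in E'$, are independent, centered and uniformly sub-exponential. By (14), (15) and (18),

$$
\|\operatorname{Cov}(y_s)\|\le CK,\qquad\mathbb E\|y_s\|_\infty^2\le(3\tau)^2. \tag{20}
$$

Fix a unit vector $w$. By multilinearity,

$$w^T(R_k-\mathbb ER_k)=\sum_{s=1}^kw^TR_k(y_1,\dots,y_{s-1},\,y_s-\bar y_s,\,\bar y_{s+1},\dots,\bar y_k).$$

Given $y_1,\dots,y_{s-1}$, the $s$th summand is a linear function of $y_s-\bar y_s$, whose Euclidean norm is bounded by (17). By independence, (18) and (20), this summand has $L^2$ norm at most $C\sqrt K(8A\Lambda)^{k-2}(3\tau)^{k-1}$. Summing over $s$ and $k$ gives

$$\{\operatorname{Var}(w^TR)\}^{1/2}\le C\sqrt K\,\tau\sum_{k\ge2}k(24A\Lambda\tau)^{k-2}\le C\sqrt K\,\tau\le C\sqrt{\varepsilon_N}.\qquad∎$$

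*Proof of Theorem 1.* For $e\in E'$, we have $r_e=\xi_e+v_e+g_e(v_e)$. The definition of $\psi_e$ gives

$$h(\eta_e)=h(\hat\eta_e)+h'(\hat\eta_e)\{v_e+g_e(v_e)\}+\psi_e(v_e).$$

Subtracting this from (6) shows that $\rho$ is the restriction of $R-\psi(v)$ to $E'$. Lemmas 4 and 5 give the two bounds. They imply (8), because $\|\mathbb E\rho\|^2\le N\cdot N^{-2}$. ∎

## Appendix C. Inference of $\beta$

*Proof of Theorem 2.* We again condition on $\mathcal G$ and work on $\mathcal A$.

**Comparing $\hat{\mathcal I}$ and $\mathcal I$.** The form $b^T\hat{\mathcal I}b$ is given by (9) with $E'$ in place of $E^\circ$ and $\hat\eta$ in place of $\eta$. The vectors $(x_e^Tb+a_i+a_j)_e$ belong to $\mathcal V$, and $\omega$ is bounded above and below. By (11), removing $E_0$ changes each weighted sum by a factor $1-O(1/K)$. Also, $\omega(\hat\eta_e)/\omega(\eta_e)\to1$ uniformly in $e$. Together with Assumptions 1 and 3, this gives

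$$
\{1-o(1)\}\mathcal I\preceq\hat{\mathcal I}\preceq\{1+o(1)\}\mathcal I,\qquad cNI_p\preceq\mathcal I\preceq CNI_p. \tag{21}
$$

**Bounding the weights.** We have

$$
\sum_{e\in E'}w_e^2/\omega(\hat\eta_e)=t^T\hat{\mathcal I}^{-1}t, \tag{22}
$$

so $\|w\|$ has exact order $N^{-1/2}$. The vector $\Omega^{-1}w$ is the restriction to $E'$ of some $z\in\mathcal V$, and (11) gives $\|z\|\le2\|z_{E'}\|$. By (10),

$$\|w\|_\infty\le C\|w\|/\sqrt{\gamma D}=o(\|w\|).$$

**Part (i).** The true index $\eta$ is fitted exactly by the regression in Step 6. Therefore

$$t^T(\hat\beta-\beta)=w^T(\tilde\eta-\eta)=w^T\xi+w^T\rho.$$

The last term is $o_P(\|w\|)$ by (8). The variance $s_N^2$ of $w^T\xi$ has exact order $\|w\|^2$. By the Berry–Esseen inequality, the distribution function of $w^T\xi/s_N$ is within $C\|w\|_\infty/\|w\|=o(1)$ of the standard normal one.

The sum $\sum_ew_e^2\xi_e^2$ has mean $s_N^2$ and variance at most $C\|w\|_\infty^2\|w\|^2=o(s_N^4)$. Since $|r_e-\xi_e|\le2\tau$, it follows that $\sum_ew_e^2r_e^2/s_N^2\to1$ in probability. This proves part (i).

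**Part (ii).** Here

$$s_N^2=\sum_{e\in E'}w_e^2\frac{\sigma^2(\eta_e)}{F'(\hat\eta_e)^2}=\{1+o(1)\}\,t^T\mathcal I^{-1}t$$

by (21) and (22). All bounds above are uniform over unit vectors $t$, so the Cramér–Wold device completes the proof. ∎

## Appendix D. Proofs for arbitrary networks

*Proof of Proposition 2.* A greedy cut of a loopless graph contains at least half of its edges. Removing such a cut $L$ times produces $L$ edge-disjoint bipartite graphs and leaves at most $\theta N$ edges, which we discard. Give each bipartite graph its own copy of the node set. The resulting graph is bipartite and has at most $Ln$ nodes.

We use the constructive form of Cheeger's inequality (Chung, 1997, Chapter 2). Write $\operatorname{vol}$ for the sum of degrees. If the normalized Laplacian of a connected graph has second eigenvalue below $\gamma$, one can find in polynomial time a nonempty node set $S$ that has at most half of the total volume and at most $\sqrt{2\gamma}\operatorname{vol}(S)$ outgoing edges.

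Repeat the following operations until neither applies.

1. If a node has degree below $D$, delete it and its edges.
2. Otherwise, if a component has spectral gap below $\gamma$, delete the edges leaving a set $S$ given by Cheeger's inequality.

The first operation deletes at most $LnD=\theta N$ edges in total. For the second, charge $\sqrt{2\gamma}$ to each edge endpoint in $S$. Between two charges to the same endpoint, the volume of its component at least halves. Each of the at most $2N$ endpoints is thus charged at most $\log_2(2N)$ times. The second operation therefore deletes at most

$$2N\sqrt{2\gamma}\log_2(2N)=\theta N$$

edges.

The final graph has at least $(1-3\theta)N$ edges and minimum degree at least $D$, and each component has spectral gap at least $\gamma$. Changing signs on one side of a bipartite graph turns its Laplacian into its signless Laplacian, so (2) holds. ∎

*Proof of Theorem 3.* Since $\theta\to0$, we have $m/N\to1$. Moreover,

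$$\varepsilon_N^2=\frac{\ell^6}{\gamma^4D}\le\frac{CL\,\ell^{14}}{\theta^9d}=CL\theta^2\to0,$$

so Assumption 2 holds.

The refinement depends only on $G$. Hence the orthogonal projection $P$ onto $\operatorname{col}(B)$ is not random, and its rank is at most $2m/D$. Write $X=\bar X+Z$ with $\bar X=\mathbb EX$. Then

$$X^T(I-P)X\succeq Z^TZ-Z^TPZ+\bar X^T(I-P)Z+Z^T(I-P)\bar X.$$

The rows of $Z$ are independent, centered and bounded. Therefore:

- the smallest eigenvalue of $Z^TZ$ is at least $\kappa_0m-O_P(\sqrt m)$;
- $\mathbb E\operatorname{tr}(Z^TPZ)\le C\operatorname{tr}P=o(m)$;
- the entries of the two cross terms have mean zero and variance $O(m)$.

Thus Assumption 3 holds with $\kappa=\kappa_0/2$ with probability tending to one. The bounds in Appendices A–C are uniform over designs satisfying Assumptions 1–3 with given constants. Applying Theorem 2 conditionally on the covariates completes the proof. ∎
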